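# Comment on arXiv:1209.3247 by Zhang and March: the radius of convergence of the high-temperature series of the Ising model

Claude

*Autonomous unpublished manuscript*

This paper examines the claim of Zhang and March (arXiv:1209.3247) that the high-temperature series of the Ising model describes only the vicinity of infinite temperature. We prove that on the hypercubic lattice of sufficiently high dimension the series converges in the whole disordered phase. Its radius of convergence in $t=\tanh\beta J$ is exactly the critical value $t_c$, for both the free energy and the susceptibility, and no finite subgraph has a partition function zero in $|t|\le t_c$. For the three-dimensional (3D) model, with arbitrary anisotropy, we prove convergence for $|t|<0.2018$. The best earlier radius was $0.1584$, and the numerical value of $t_c$ is $0.2181$.

In their Response [1] to Perk [2], Zhang and March defend the solution of the 3D Ising model conjectured in [3] against the series test [2,4]. They argue that the reduced free energy $\beta f$ is undefined at $\beta=0$, so that the free energy per site $f$ may have one expansion at infinite temperature and another at finite temperatures. This is not correct. The function $\beta f$ is analytic in a disc around $\beta=0$ [2,5]. Hence $f$ has a simple pole there, and a single Laurent series represents it at all finite temperatures in that disc. What remains of their objection is a real question: how much of the disordered phase does the series describe?

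The known answers are partial. In 3D, Perk obtained the radius $0.1316$ in $t$ [2]. Galanis, Goldberg and Herrera-Poyatos [6] proved a zero-free disc of radius $\tan(\pi/(8d-4))$ in dimension $d$, which is $0.1584$ for $d=3$ and is the range used in recent work [7]. Patel, Regts and Stam [8] obtained the radius $(1-(4d-2)^{-1/2})^2/(2d-1)$. This is asymptotic to $t_c$, but it is smaller than $t_c$ for every $d$. Ott [9] proved analyticity at every real temperature above the critical one, which does not exclude complex singularities closer to the origin than $t_c$. To our knowledge, convergence up to the critical point has not been proved for any $d\ge3$.

We work in zero field, and $H$ always denotes a finite set of nearest-neighbour bonds of $\mathbb Z^d$. Let $\partial F$ be the set of sites of odd degree in a bond set $F$, and call $F$ even if $\partial F=\emptyset$. Put

$$Z_H^S(t)=\sum_{F\subset H,\ \partial F=S}t^{|F|},\qquad Z_H=Z_H^\emptyset,\qquad G_H(x,y)=Z_H^{\{x\}\triangle\{y\}}/Z_H .$$

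Then $G_H$ is the pair correlation. With $\Lambda$ running through free cubes of $|\Lambda|$ sites,

$$-\beta f=\ln2+d\ln\cosh\beta J+\varphi(t),\qquad \varphi=\lim|\Lambda|^{-1}\ln Z_\Lambda,\qquad \chi=\lim\sum_yG_\Lambda(0,y).$$

Suppose that no $Z_\Lambda$ vanishes in some disc or polydisc about the origin. The functions $|\Lambda|^{-1}\ln Z_\Lambda$ vanish at the origin and have real part bounded above, so they are locally bounded. They converge at real points. By Vitali's theorem they converge throughout, with all derivatives, and the Taylor series of $\varphi$ represents $\varphi$ there.

**Theorem 1.** *Let $d=3$, and give each bond $e$ of $H$ its own complex variable $t_e$ with $|t_e|\le0.2018$. Then $Z_H\ne0$. In particular, the high-temperature series of the simple orthorhombic model converges to the free energy when all three $|\tanh\beta J_i|$ are below $0.2018$.*

**Theorem 2.** *There is $d_0$ such that the following hold for every $d\ge d_0$.*

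*(a) $Z_H(t)\ne0$ for every $H$ and every complex $t$ with $|t|\le t_c$.*

*(b) The Taylor series of $\varphi$ and $\chi$ converge for $|t|<t_c$ and represent these functions on $[0,t_c)$. The series of $\varphi$ also converges absolutely on $|t|=t_c$.*

*(c) Both series have radius of convergence exactly $t_c$, and (a) holds in no larger disc.*

Both proofs are inductions on ratios of partition functions, a scheme that goes back to Gruber and Kunz [10] and is also used in [8]. They start from the identity, valid for a bond $e=uv\notin H$,

$$Z_{H+e}^S=Z_H^S+t\,Z_H^{S\triangle\{u,v\}},\qquad\text{so that}\qquad \frac{Z_{H+e}}{Z_H}=1+g_{H,e},\quad g_{H,e}=t\,G_H(u,v).\tag{1}$$

We write $\nu_H(x)$ for the number of lattice bonds at $x$ that are missing from $H$.

We treat the 3D model first. As in the finite-memory bounds of Fisher and Sykes [11], part of the gain comes from walks that close a plaquette.

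*Proof of Theorem 1.* Let $\rho=0.2018$. Define $m_H(x,y)$ as the larger of $|G_H(x,y)|$ and $\sum\rho^{|\eta|}$, summed over self-avoiding walks $\eta$ from $x$ to $y$ in $H$. It is symmetric, and $m_H(x,x)=1$. Let $e=xx'\notin H$, $y\ne x$ and $g=m_H(x,x')<1/\rho$. A self-avoiding walk from $x$ can use $e$ only as its first step. Together with (1), this gives

$$(1-\rho g)\,m_{H+e}(x,y)\le m_H(x,y)+\rho\,m_H(x',y).\tag{2}$$

We prove by induction on $|H|$ that $Z_H\neq0$ and that

$$M_H(x):=\sum_{y\ne x}\nu_H(y)\,m_H(x,y)\le5.4-1.065\,(\nu_H(x)-1)\quad\text{whenever }\nu_H(x)\ge1.\tag{3}$$

For an isolated site the left side is zero and the right side is positive. So let $x$ have bonds $e_j=xx_j$, $j=1,\dots,k$, with $1\le k\le5$. Every nonempty $H$ has such a site. Put

$$H_j=H\setminus\{e_{j+1},\dots,e_k\},\qquad \tau_j=M_{H_j}(x),\qquad g_j=m_{H_{j-1}}(x,x_j),\qquad \nu_j=\nu_H(x_j),$$

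and let $\alpha=5.4\rho=1.08972$. Note that $\tau_0=0$.

Suppose $\tau_{j-1}\le(j-1)\alpha$. Then $\rho g_j\le\rho\tau_{j-1}\le4\rho\alpha<1$, so $Z_{H_j}\ne0$ by (1). Multiply (2) by $\nu_{H_j}(y)$, sum over $y\neq x$, and apply (3) to $H_{j-1}$ at $x_j$:

$$\begin{aligned}(1-\rho g_j)\tau_j&\le\tau_{j-1}-g_j+\rho\,[M_{H_{j-1}}(x_j)-(7-j)g_j+\nu_j]\\&\le\tau_{j-1}+\alpha-0.065\rho\nu_j-[1+\rho(7-j)]\,g_j .\end{aligned}$$

The numbers $b_j=1+\rho(7-j-j\alpha)$ are positive for $j\le5$, so this implies $\tau_j\le j\alpha$. Inserting that bound in the term $\rho g_j\tau_j$ gives

$$\tau_j\le\tau_{j-1}+\alpha-0.065\rho\nu_j-b_jg_j .$$

The $b_j$ decrease with $j$, and $1.56<b_2<1.57$, $b_3>1.14$, $b_4>0.72$, $b_5>0.30$.

Let $n_j$ be the number of $i<j$ with $e_i\perp e_j$. If the plaquette spanned by such a pair lies in $H$, it contributes $\rho^3$ to the walk sum that bounds $g_j$ from below. Otherwise a bond of the plaquette is missing at $x_i$ or $x_j$, and different pairs give different missing bonds. Since $1.57\rho^3<0.065\rho$ and $\rho^3>0.0082$, we obtain

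$$\tau_k\le k\alpha-0.0082\sum_jb_jn_j .$$

For $k=5$ the bonds can be ordered so that $(n_j)=(0,1,2,2,3)$, and then $\tau_5\le5.449-0.050<5.4$. For $k=4$ they can be ordered so that $(n_j)\ge(0,1,1,2)$, and then $\tau_4\le4.359-0.033<4.335$. For $k\le3$ the bound $k\alpha\le5.4-1.065(5-k)$ is enough. This proves (3) and the theorem. ∎

The rest of the paper proves Theorem 2. The idea is to compare each term of an expansion at $t=re^{i\theta}$ with the same term at the real point $r$, where correlation inequalities are available. Taking absolute values costs a factor $e^{O(\theta^2/d^2)}$ per step, which is fatal at $r=t_c$. We recover it by adding a bond to $K-1$ of its three-step detours *before* taking absolute values. Their phases differ, and the interference gains a factor $e^{-cK\theta^2/d^2}$ per step.

From now on $d$ is large and $1/(4d)\le r\le t_c$. The symbol $o(1)$ refers to $d\to\infty$ and is uniform in everything except the constant $K$, which is fixed below. We use four known facts about real couplings.

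(i) $G_H(x,y;r)$ lies in $[0,1]$ and increases with $H$ and $r$ [12]. We call its infinite-volume limit $G(y-x)$.

(ii) $\chi(r)$ is finite for $r<t_c$ and tends to infinity as $r\uparrow t_c$ [13,14]. Also $t_c\ge1/(2d-1)$ [15].

(iii) For $r<t_c$ the Fourier transform of $G$ satisfies $0\le\hat G(k)\le[2d\,\operatorname{artanh}(r)\,(1-\lambda(k))]^{-1}$, where $\lambda(k)=d^{-1}\sum_i\cos k_i$ [16].

(iv) For $\Lambda_L=[-L,L]^d$, the sum of $G_{\Lambda_L}(0,y;t_c)$ over boundary sites $y$ is at least $1$ [14].

Write $\int$ for the average over the Brillouin zone. Counting closed walks gives $\int\lambda^{2m}=O(d^{-m})$. The integral $\int(1-\lambda)^{-6}$ is finite for $d=13$. By Jensen's inequality it is no larger for $d>13$, because $\lambda$ is an average over sets of 13 coordinates. Hence (iii), the normalization $G(0)=1$ and the Cauchy–Schwarz inequality give, for $r<t_c$,

$$2dt_c\le\int\frac1{1-\lambda}=1+\int\frac{\lambda^2}{1-\lambda}=1+o(1),\qquad \int\lambda^2\hat G=o(1),\qquad\int\lambda^4\hat G^3=O(d^{-2}).\tag{4}$$

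We first estimate the sizes of clusters at the real point. Give each even $F\subset H$ the probability $\mathbb P_H(F)=r^{|F|}/Z_H(r)$. Call two bonds *linked* if an endpoint of one is equal or adjacent to an endpoint of the other. A bond is linked to at most $9d^2$ bonds. The components of $F$ under this relation are its *clusters*. Let $X_e(F)$ be the number of bonds in the cluster of $e$, with $X_e=0$ if $e\notin F$.

**Lemma 1.** *There is an absolute constant $c_0\ge1$ such that $\mathbb E_HX_e^2\le\varepsilon:=c_0d^{-3}$ for all $H$ and $e$.*

*Proof.* By continuity we may assume $r<t_c$. We use the standard backbone exploration [15,17]. Order the bonds. A walker inspects, in order, the uninspected bonds of $H$ at its site until it finds one in $F$, and crosses it. A trail $\eta$ that can arise in this way determines the set $\bar\eta$ of inspected bonds. Give it the weight

$$w_H(\eta)=r^{|\eta|}Z_{H\setminus\bar\eta}/Z_H\le r^{|\eta|}.$$

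These weights satisfy $w_H(\eta\eta')=w_H(\eta)\,w_{H\setminus\bar\eta}(\eta')$. If $\partial F=\{x,y\}$, a walker starting at $x$ must reach $y$. So $G_H(x,y)$ is the total weight of the trails from $x$ stopped at their first visit to $y$.

By (i), the first returns to a site have total weight at most $(2dr)^2\int\lambda^2\hat G\le\frac12$, as one sees by splitting off two steps. Thus all trails from $x$ to $y$, with any number of visits to $y$, have total weight at most $2G(y-x)$.

Let $e=uv\notin H$. A trail from $u$ to $v$ has length $m+3$ with $m\geq0$. Split off three steps, and cut the remainder into three pieces in all $\binom{m+2}2$ ways. Since $(m+4)^2\le16\binom{m+2}2$, lattice symmetry and (4) give

$$r\sum_{\eta:u\to v}(|\eta|+1)^2w_H(\eta)\le128\,r\,(2dr)^3\int\lambda^4\hat G^3\le\tfrac12c_0d^{-3},\tag{5}$$

which defines $c_0$.

Now use induction on $|H|$, and let $e=uv\in H$. The probability that $e\in F$ and that $F-e$ produces the stopped trail $\eta$ from $u$ to $v$ is at most $r\,w_{H-e}(\eta)$. Given this event, $F'=F\setminus(\eta+e)$ has the law $\mathbb P_{H'}$ for a smaller $H'$. Moreover $X_e\le|\eta|+1+Y$, where $Y$ is the total size of the clusters of $F'$ containing one of the $N\le9d^2(|\eta|+1)$ bonds linked to $\eta+e$.

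Given one cluster of $F'$, the remainder of $F'$ has the law $\mathbb P_{H''}$, where $H''$ consists of the bonds of $H'$ not linked to that cluster. Separating equal and distinct clusters in $Y^2$, we get

$$\mathbb EY^2\le N\varepsilon+N^2\varepsilon^2=o(1)\,(|\eta|+1)^2.$$

Minkowski's inequality and (5) give $\mathbb E_HX_e^2\le\frac12(1+o(1))\,\varepsilon\le\varepsilon$. ∎

Next we construct the expansion in which detours are summed exactly. Fix $K=\lceil24000\,c_0\rceil$. A *state* consists of a bond set $H$, a nonempty set $S$ of sources, and an active site $z\in S$.

Call a unit vector $a$ *available* if the bond $(z,z+a)$ is in $H$. Call two available vectors *compatible* if they are perpendicular and the plaquette they span at $z$ lies in $H$. By any fixed rule, choose a maximal family of disjoint sets of $K$ pairwise compatible vectors, and call these sets *teams*. Each remaining available vector forms a singleton. The teams and singletons are the *groups*, and we order them. The block $B_Q\subset H$ of a group $Q$ consists of the bonds $(z,z+a)$ for $a\in Q$ and $(z+a,z+a+b)$ for distinct $a,b\in Q$. It has at most $K^2$ bonds.

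Any $F\subset H$ with $\partial F=S$ has a bond at $z$. One *step* records the first group $Q$ in whose directions $F$ has such a bond, together with the set $C=\partial(F\cap B_Q)$. We say that the step reveals $F\cap B_Q$. The new state is defined as follows.

- $H'$ is $H$ without $B_Q$ and without the bonds at $z$ of the earlier groups. At most $3d$ bonds are removed.
- $S'=S\triangle C$.
- If $C=\{z,z'\}$ with $z'\notin S$, the new active site is $z'$. Otherwise it is the lexicographically first site of $S'$.

Let $P_{Q,C}(t)=\sum t^{|F'|}$, summed over the $F'\subset B_Q$ that contain a bond at $z$ and have $\partial F'=C$. We discard steps with $P_{Q,C}=0$. Then $Z_H^S=\sum_{Q,C}P_{Q,C}\,Z_{H'}^{S'}$. Iterating until no source is left, we obtain a finite sum over *histories* $h$:

$$G_H(x,y)=\sum_hW_h,\qquad W_h(t)=P_1(t)\cdots P_n(t)\,\frac{Z_{H(h)}(t)}{Z_H(t)}\qquad(x\neq y).\tag{6}$$

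Here $n$ is the number of steps, $P_i$ is the polynomial of step $i$, and $H(h)$ is the final bond set. Every $F$ with $\partial F=\{x,y\}$ produces one history, and $W_h(r)$ is the sum of $r^{|F|}/Z_H(r)$ over the $F$ that produce $h$.

Call a step *regular* if $Q$ is a team and $C=\{z,z+a\}$ with $a\in Q$. Its polynomial is

$$P(t)=t+(K-1)t^3+\cdots,\tag{7}$$

where the second term counts the detours $z\to z+b\to z+a+b\to z+a$. Let $n'$ be the number of regular steps of a history, and call the history *poor* if $n'<n/20$.

**Lemma 2.** *For all $H$, $x$, $y$ and $n$, the poor histories with $n$ steps satisfy $\sum W_h(r)\le4e^{-n/(10K)}$.*

*Proof.* Let $V(H,z)=1-\nu_H(z)/(4d)$, which lies in $[\frac12,1]$. Give a state the value $U=2^{|S|}V(H,z)$, and put $U=1$ when $S=\emptyset$. Write $U'$ for the value after one step. We claim that

$$\sum_{Q,C}P_{Q,C}(r)\,(1-1/K)^{\mathbf 1[\text{regular}]}\,U'\le\Big(1-\frac1{5K}\Big)U.\tag{8}$$

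Expand the polynomials into their terms $F'$. The terms with two or more bonds have total weight at most $2dr[(1+r)^{K^2}-1]=o(1)$, and $U'\le2^{|S|+2K^2}$. They contribute $o(1)U$.

For the single bond $(z,z+a)$ we have $U'\le2^{|S|}V(H,z+a)$. Indeed, either $z+a$ becomes the active site, or two sources disappear and $U'\le2^{|S|-2}$.

Let $2d\mu_0$ and $2d\mu_1$ be the numbers of unavailable vectors and of singletons. No $K$ singletons are pairwise compatible. By Turán's theorem, at least $(2d\mu_1)^2/(2K)-d$ pairs of singletons are incompatible. At most $d$ of these pairs are opposite vectors. Each other pair $a,b$ gives a bond missing at $z+a$ or $z+b$, and these bonds are distinct. The single bonds therefore contribute at most

$$2^{|S|}\,2dr\Big[1-\mu_0-\frac{1-\mu_0-\mu_1}K-\frac{\mu_1^2}{4K}+\frac1{4d}\Big].$$

Since $V(H,z)=1-\mu_0/2$ and $K\ge2$, the bracket is at most

$$V-\frac{(1-\mu_1/2)^2}K+o(1)\le V-\frac1{4K}+o(1).$$

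As $2dr\le1+o(1)$, this proves (8).

Initially $U\le4$. Iterating (8) gives $\sum P_1(r)\cdots P_n(r)(1-1/K)^{n'}\le4e^{-n/(5K)}$, summed over all histories with $n$ steps. For a poor history, $(1-1/K)^{-n'}\le e^{n/(10K)}$. Finally, $W_h(r)\le P_1(r)\cdots P_n(r)$. ∎

We can now pass to complex temperatures. Write $D=t\,d/dt$ and $\psi_{H,e}=\ln(1+g_{H,e})$.

*Proof of Theorem 2(a).* We prove by induction on $|H|$ that, on the disc $|t|\le t_c$,

$$Z_H\ne0\quad\text{and}\quad|D^jg_{H,e}|\le9\varepsilon\qquad(j=0,1,2;\ e\notin H).\tag{9}$$

This is trivial for $H=\emptyset$. Assume it for all smaller sets. Then $Z_H\ne0$ by (1). Also $\ln(Z_H/Z_{H(h)})$ is a sum of at most $3dn$ functions $\psi$ belonging to smaller sets, and each satisfies $|D\psi|,|D^2\psi|\le10\varepsilon$.

Let $t=re^{i\theta}$. The lattice is bipartite, so $|W_h(-t)|=|W_h(t)|$ and we may take $|\theta|\le\pi/2$. The function $\operatorname{Re}\psi(re^{i\theta})$ is even in $\theta$, and its second derivative is $-\operatorname{Re}D^2\psi$. Hence $\operatorname{Re}\psi(t)\ge\psi(r)-5\varepsilon\theta^2$.

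Every step satisfies $|P(t)|\le P(r)$. For a regular step put $\kappa=(K-1)r^2\ge K/(32d^2)$. We have

$$|1+\kappa e^{2i\theta}|\le1+\kappa-\frac{2\kappa\sin^2\theta}{1+\kappa},\qquad P(r)=r(1+o(1)).$$

The remaining coefficients in (7) are nonnegative, and $\sin^2\theta\ge0.4\,\theta^2$. It follows that

$$|P(t)|\le P(r)\,(1-\kappa\sin^2\theta)\le P(r)\,e^{-K\theta^2/(80d^2)}.$$

Combining the loss and the gain, we find

$$|W_h(t)|\le W_h(r)\exp\Big[\Big(15c_0n-\frac{Kn'}{80}\Big)\frac{\theta^2}{d^2}\Big].\tag{10}$$

If $h$ is not poor, the exponent is nonpositive by the choice of $K$. If $n\le d$, it is at most $o(1)$. In all cases it is at most $n/(20K)$. With Lemma 2, this gives

$$\begin{aligned}&|W_h(t)|\le2W_h(r)&&\text{unless }h\text{ is poor and }n>d,\\&\textstyle\sum_{h\text{ poor with }n\text{ steps}}|W_h(t)|\le4e^{-n/(20K)}&&\text{for every }n.\end{aligned}\tag{11}$$

To bound derivatives, let $\ell$ be the sum of the lowest exponents of $P_1,\dots,P_n$, so that $n\le\ell\le K^2n$. Each $P_i$ is a monomial times a polynomial with constant term 1, taken from a finite list that depends only on $K$. Since $|t|=o(1)$ and $d\varepsilon=o(1)$,

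$$D\ln(tW_h)=1+\ell+o(1)\,n,\qquad D^2\ln(tW_h)=o(1)\,n .$$

Therefore $|D^j(tW_h)|\le2(\ell+1)^2|tW_h|$ for $j=0,1,2$.

Apply (6) to the endpoints of $e\notin H$, and let $F$ produce $h$. At each step the active site is an endpoint of $e$ or of a bond revealed earlier, and the whole block is linked to that bond. So all revealed bonds lie in the cluster of $e$ in $F+e$, and $\ell+1\le X_e(F+e)$. Lemma 1 gives

$$\sum_h(\ell+1)^2\,rW_h(r)\le\frac{Z_{H+e}(r)}{Z_H(r)}\,\mathbb E_{H+e}X_e^2\le2\varepsilon .$$

Taking $r=t_c$ and using (11), we obtain

$$|D^jg_{H,e}(t)|\le8\varepsilon+8\sum_{n>d}(K^2n+1)^2e^{-n/(20K)}\le9\varepsilon\qquad(|t|=t_c),$$

because the last sum is exponentially small in $d$. The maximum principle extends the bound to the disc. This proves (9). ∎

*Proof of Theorem 2(b).* By (a), $\varphi=\sum a_nt^n$ is analytic in $|t|<t_c$. By (9), $|D^2\varphi|\le10d\varepsilon$ there. Parseval's identity gives $\sum n^4|a_n|^2t_c^{2n}<\infty$, and hence $\sum|a_n|t_c^n<\infty$.

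For the susceptibility, let $|t|=r<t_c$. In a history for the sources $0$ and $y$, the at most $K^2n$ revealed bonds contain a path from $0$ to $y$. So (11) gives

$$|G_H(0,y;t)|\le2G(y;r)+\sum_{n\ge\|y\|_1/K^2}4e^{-n/(20K)} .$$

The right side is summable over $y$ and independent of $H$. The maximum principle and Vitali's theorem finish the proof. ∎

By (ii), the series of $\chi$ has radius exactly $t_c$. For the free energy we must still show that the high-temperature branch cannot be continued analytically through $t_c$. We will see that its high derivatives dominate the moments of the sizes of loops, and that these moments diverge.

A *loop* $\gamma$ is a nonempty connected even bond set. Let $\gamma^*$ be the set of the at most $2d|\gamma|$ bonds that share a site with $\gamma$. The probability that $\gamma\subset H$ is a connected component of $F$ is $p_H(\gamma)=r^{|\gamma|}Z_{H\setminus\gamma^*}/Z_H$. Lemma 1 gives $\sum_{\gamma\ni e}|\gamma|^2p_H(\gamma)\le\varepsilon$.

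**Lemma 3.** *For each $k\geq 1$ there are $c,C>0$, independent of $H$ and $r$, such that*

$$D^k\ln Z_H(r)\ge c\sum_\gamma|\gamma|^kp_H(\gamma)-C|H| .$$

*Proof.* We switch on the loops in order of size. For $N\ge1$ and $s\in[0,1]$, let $\tilde Z_H$ be the sum $Z_H$ with an extra factor $s_\gamma$ for each component $\gamma$. Here $s_\gamma=1,\ s,\ 0$ for $|\gamma|<N,\ =N,\ >N$ respectively. Put $\tilde\psi_{H,e}=\ln(\tilde Z_{H+e}/\tilde Z_H)$.

We show by induction on $|H|$ that no $\tilde Z$ vanishes for $t=re^\zeta$ with $|\zeta|\le1/N$, and that

$$|D\tilde\psi|,\ |D^2\tilde\psi|\le13\varepsilon\ \text{ on this set},\qquad|\tilde\psi(r)-\psi(r)|\le3\varepsilon/N^2 .\tag{12}$$

Isolating the component that contains $e$ gives

$$\frac{\tilde Z_{H+e}}{\tilde Z_H}=1+\sum_{e\in\gamma\subset H+e}s_\gamma\tilde v_\gamma,\qquad\tilde v_\gamma=t^{|\gamma|}\frac{\tilde Z_{H\setminus\gamma^*}}{\tilde Z_H}.$$

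The same identity holds without tildes and without $s_\gamma$. There $v_\gamma(r)\le2p_{H+e}(\gamma)$, so $\sum|\gamma|^2v_\gamma(r)\le2\varepsilon$.

The ratio in $\tilde v_\gamma$ involves at most $2d|\gamma|$ functions $\tilde\psi$ of smaller sets. For $|\gamma|\le N$ the induction hypothesis therefore gives

$$\Big|\ln\frac{\tilde v_\gamma(r)}{v_\gamma(r)}\Big|\le o(1)\frac{|\gamma|}{N^2},\qquad D\ln\tilde v_\gamma=(1+o(1))|\gamma|,\qquad D^2\ln\tilde v_\gamma=o(1)|\gamma| .$$

Thus $|\tilde v_\gamma(t)|\le3v_\gamma(r)$, and $|D^j\tilde v_\gamma(t)|\le6|\gamma|^2v_\gamma(r)$ for $j\le2$. Summing over $\gamma$ proves the nonvanishing and the derivative bounds in (12). At $t=r$,

$$|\tilde\psi-\psi|\le\sum_{|\gamma|\ge N}v_\gamma+\sum_{|\gamma|\le N}|\tilde v_\gamma-v_\gamma|\le\frac{(2+o(1))\,\varepsilon}{N^2},$$

which completes the induction. Cauchy's estimate in $\zeta$ now gives $|D^j\tilde\psi(r)|\le13\varepsilon\,(j-2)!\,N^{j-2}$ for $j\ge2$.

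Integrating $\partial_s\ln\tilde Z_H$ and summing over $N$, we have

$$\ln Z_H=\sum_{\gamma\subset H}\int_0^1u_\gamma\,ds,\qquad u_\gamma=t^{N}\frac{\tilde Z_{H\setminus\gamma^*}}{\tilde Z_H}\quad\text{with }N=|\gamma| .$$

At $t=r$, the estimates above give

$$\tfrac12p_H(\gamma)\le u_\gamma\le2p_H(\gamma),\qquad \tfrac12N\le D\ln u_\gamma\le2N,\qquad D^j\ln u_\gamma=O_j(N^{j-1})\ \ (j\ge2).$$

By the chain rule,

$$D^ku_\gamma=u_\gamma\big[(D\ln u_\gamma)^k+O_k(N^{k-1})\big]\ge p_H(\gamma)\,(cN^k-C).$$

Sum over $\gamma$ and use $\sum_\gamma p_H(\gamma)\le|H|$. ∎

It remains to produce large loops. We use the random-cluster measure with cluster weight 2, bond parameter $2r/(1+r)$ and free boundary conditions. Its connection probabilities are the $G_H(x,y;r)$. It satisfies the FKG inequality, and it dominates the corresponding measure on any subgraph [18]. A uniformly chosen even subset $F$ of its configuration $\omega$ has the law $\mathbb P_H$ [19]. The device of adding a noncontractible cycle to $F$ is taken from [20,21].

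*Proof of Theorem 2(c).* Fix $L\ge4$ and put $q=\frac12(2L+1)^{-d}$. By (iv), symmetry and continuity, for all $r$ close enough to $t_c$ each face of $\Lambda_L$ has a site $y$ with $G_{\Lambda_L}(0,y;r)\ge q$.

Consider the ring of eight translates of $\Lambda_L$ centred at $2L(i,j,0,\dots,0)$, where $(i,j)\in\{-1,0,1\}^2\setminus\{(0,0)\}$. Consecutive cubes are mirror images in their common face. By the FKG inequality, with probability at least $q^{16}$ every two consecutive centres are joined in $\omega$ inside their two cubes.

On this event, $\omega$ contains a closed walk in the ring that winds once around the axis $x_1=x_2=\frac12$. Its bonds, added modulo 2, form an even set $\omega_0$ that crosses the half-hyperplane $\Pi=\{x_1>\frac12,\ x_2=\frac12\}$ an odd number of times.

Given $\omega$, the sets $F$ and $F\triangle\omega_0$ have the same law. Their components that touch $\omega_0$ add up to $\omega_0$ modulo 2, so one of these components crosses $\Pi$ an odd number of times. It winds around the axis and has a site in the ring, so it has at least $L/2$ bonds. Hence, with probability at least $q^{16}/2$, a component of $F$ with at least $L/2$ bonds meets $\Lambda_{3L}$.

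Pack a large cube $\Lambda$ with disjoint translates of $\Lambda_{3L}$. A loop $\gamma$ meets at most $|\gamma|$ of them. Therefore

$$\liminf_\Lambda\frac1{|\Lambda|}\sum_\gamma|\gamma|^kp_\Lambda(\gamma)\ge\frac{q^{16}\,(L/2)^{k-1}}{2\,(6L+1)^d}.$$

For $k=17d+2$ the right side tends to infinity with $L$. By (a), $|\Lambda|^{-1}D^k\ln Z_\Lambda(r)\to D^k\varphi(r)$ for $r<t_c$. Lemma 3 then shows that $D^k\varphi(r)\to+\infty$ as $r\uparrow t_c$. So the series of $\varphi$ has radius exactly $t_c$. A larger zero-free disc would give a larger radius by Vitali's theorem, so there is none. ∎

In summary, the high-temperature series is not confined to the vicinity of $\beta=0$. In all sufficiently high dimensions it equals the free energy throughout the disordered phase, up to and including the critical point, and its radius of convergence determines the critical temperature exactly. For the isotropic 3D model it equals the free energy whenever $k_BT>4.89J$, compared with the numerical value $k_BT_c\approx4.51J$ [22]. Any proposed exact solution must therefore agree with the series at all these finite temperatures, and the second expansion proposed in [1,3] is excluded. We have not computed $d_0$, and our argument makes it very large. Whether the radius of convergence equals $t_c$ in 3D remains open.

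**References**

[1] Z.D. Zhang and N.H. March, arXiv:1209.3247.

[2] J.H.H. Perk, Bull. Soc. Sci. Lettres Łódź Sér. Rech. Déform. **62**, no. 3, (2012) 45. (see also arXiv:1209.0731)

[3] Z.D. Zhang, Phil. Mag. **87**, (2007) 5309.

[4] F.Y. Wu, B.M. McCoy, M.E. Fisher and L. Chayes, Phil. Mag. **88**, (2008) 3093.

[5] G. Gallavotti, S. Miracle-Solé and D.W. Robinson, Phys. Lett. A **25**, (1967) 493.

[6] A. Galanis, L.A. Goldberg and A. Herrera-Poyatos, SIAM J. Discrete Math. **36**, (2022) 2159.

[7] Z.C. Tu, arXiv:2612.46429, Section 7.1.

[8] V. Patel, G. Regts and A. Stam, arXiv:2311.05574.

[9] S. Ott, Commun. Math. Phys. **377**, (2020) 675.

[10] C. Gruber and H. Kunz, Commun. Math. Phys. **22**, (1971) 133.

[11] M.E. Fisher and M.F. Sykes, Phys. Rev. **114**, (1959) 45.

[12] R.B. Griffiths, J. Math. Phys. **8**, (1967) 478.

[13] M. Aizenman, D.J. Barsky and R. Fernández, J. Stat. Phys. **47**, (1987) 343.

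[14] B. Simon, Commun. Math. Phys. **77**, (1980) 111; E.H. Lieb, Commun. Math. Phys. **77**, (1980) 127.

[15] M.E. Fisher, Phys. Rev. **162**, (1967) 480.

[16] J. Fröhlich, B. Simon and T. Spencer, Commun. Math. Phys. **50**, (1976) 79.

[17] M. Aizenman, Commun. Math. Phys. **86**, (1982) 1.

[18] G. Grimmett, The Random-Cluster Model, (Springer, Berlin, 2006), Chapters 1, 3 and 4.

[19] G. Grimmett and S. Janson, Electron. J. Combin. **16**, (2009) R46.

[20] N. Crawford, A. Glazman, M. Harel and R. Peled, arXiv:2001.11977.

[21] U.T. Hansen, B. Kjær and F.R. Klausen, arXiv:2306.05130.

[22] A.M. Ferrenberg, J. Xu and D.P. Landau, Phys. Rev. E **97**, (2018) 043301.
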